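\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defin}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Y}{\mathcal{Y}}

\title[The affine plank conjecture up to a subpolynomial factor]{Bang's Affine Plank Conjecture up to a Subpolynomial Factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bang conjectured in 1951 that if planks cover a convex body in $\R^d$, then their relative widths sum to at least $1$. Ball proved this for centrally symmetric bodies. For general bodies, the strongest bound known to us is $2/(1+\sqrt d)$, due to Bakaev and Yehudayoff. We prove that for a covering by $k$ planks the sum is at least $\exp(-O(\sqrt{\log d\cdot\log\log k}\,))$. This is $k^{-o(1)}$ in every dimension, and it is $d^{-o(1)}$ when $k\le\exp(d^{o(1)})$. As a consequence, any $k$ hyperplanes miss a homothetic copy of the body that lies inside it and has ratio $k^{-1-o(1)}$, which is the exponent predicted by Davenport's conjecture. We also prove a bound of order $d^{-1/3}(\log d)^{-1/6}$ that holds for any number of planks. Both results start from a scale-invariant log-determinant problem resembling the Partial Correlation Graphical LASSO. The conjectured constant $1$ is not reached.
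\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A plank is the closed region between two parallel hyperplanes. Answering a question of Tarski, Bang \cite{Bang} showed that the widths of planks covering a convex body add up to at least the minimal width of the body. This statement depends on the choice of a Euclidean structure. Stretching one coordinate changes it, although the covering remains a covering. Bang therefore asked for an invariant version, in which each plank is measured against the width of the body in the direction of that plank.

Known proofs for symmetric bodies start at the centre and add one displacement for each plank. Without symmetry there is no canonical centre. The displacements may also add up in a direction in which the body offers little room, and this costs a power of the dimension. This paper reduces that cost to a subpolynomial factor.

\subsection{Problem setup}

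Let $K\subset\R^d$ be a convex body, that is, a compact convex set with nonempty interior. Every plank can be written as
\begin{equation}\label{eq:plank}
P=\{x\colon |\ip{a}{x}-t|\le w/2\},\qquad\text{where}\quad \max_{u\in K-K}\ip{a}{u}=1 .
\end{equation}
The number $w$ is the \emph{relative width} of $P$. It does not change under affine maps. Throughout, $K$ is covered by $k$ planks and $W$ is the sum of their relative widths. The \emph{affine plank conjecture} \cite{Bang} asserts that $W\ge1$.

An equivalent form goes back to Davenport; see \cite{Alexander}. It asserts that for any $k$ hyperplanes, $K$ contains a translate of $\frac1{k+1}K$ whose interior meets none of them.

\subsection{Literature review}

Ball \cite{Ball} proved the conjecture for centrally symmetric $K$. His proof rescales the rows of a matrix so that, after an orthogonal transformation, it becomes positive semidefinite with unit diagonal. It then applies Bang's lemma on choices of signs. Together with John's theorem \cite{John}, Ball's result gives $W\ge 1/d$ for all bodies. Gardner \cite{Gardner} showed that the natural approach through a single measure on $K$ fails in general. Recently, Bakaev and Yehudayoff \cite{BY} proved
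\begin{equation}\label{eq:BY}
W\ge\frac{2}{1+\sqrt d}.
\end{equation}
We know of no stronger general bound. One may always assume $d\le k$, so \eqref{eq:BY} gives a ratio of order $k^{-3/2}$ in Davenport's problem.

Our normalization has an analogue in statistics. The Partial Correlation Graphical LASSO \cite{Carter} writes a precision matrix as $DRD$, where $D$ is diagonal and $R$ has unit diagonal, and penalizes the scale-free factor $R$. Bogdan, Chojecki, Hejn\'y, Ko{\l}odziejek and Wallin \cite{PCG} analyse this nonconvex log-determinant problem through its stationarity equations, in which the diagonal scale can be read off from $R$ and is linked to the scaling problem of Marshall and Olkin \cite{MO}. We use a similar scaling viewpoint, and none of their theorems. We optimize a scale-free criterion over inner products in which the chords of $K$ have length at most $1$. The diagonal multiplier in the stationarity equation then tells us how much room each chord receives, and so where the centre should be. The criterion is a regularized form of Tyler's likelihood \cite{Tyler}, and the resulting position of $K$ is related to those of John and Ball.

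Other ingredients have precedents as well. Successive displacements aimed at the hyperplanes that remain nearby are used for slicing the hypercube by Sauermann and Xu \cite{SX}, building on Klein \cite{Klein}, and by Xie \cite{Xie}, whose bound has a loss similar in shape to ours. Sums of exponentials are a standard way to control many linear forms at once \cite{Spencer}. The proof of Lemma~\ref{lem:directions} uses the familiar telescoping of rank-one updates, and the last step in the proof of Theorem~\ref{thm:dim} is Bang's lemma.

\subsection{Contribution of the paper}

Our contributions are the following.

\textbf{A subpolynomial loss}: We prove $W\ge\exp(-22\sqrt{\log(2d)\log L}\,)$, where $L=2\log_2(4k)$ (Theorem~\ref{thm:main}). In particular, Davenport's conjecture holds up to a factor $k^{o(1)}$, uniformly in the dimension (Corollary~\ref{cor:dav}).

\textbf{A better exponent for any number of planks}: We replace $d^{-1/2}$ in \eqref{eq:BY} by $d^{-1/3}$, up to a logarithmic factor and with no dependence on $k$ (Theorem~\ref{thm:dim}).

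\textbf{A substitute for Bang's lemma}: Lemma~\ref{lem:move} moves a point away from clusters of hyperplanes while keeping every linear form in a prescribed finite family small. It requires no symmetry of the underlying matrix.

These results fall short of the conjecture itself. We prove neither $W\ge1$ nor a lower bound by an absolute constant.

\subsection{Structure of the paper}

Section~\ref{sec:constr} presents the normalization and the two steps that we alternate to construct an uncovered point. Section~\ref{sec:bounds} states the lower bounds. All proofs are given in Appendix~\ref{sec:proofs}, and they are self-contained.

\subsection{Notation}

We write $|x|$ for the Euclidean norm, $|J|$ for the size of a finite set, and $[n]=\{1,\dots,n\}$. The identity matrix is $I$, and $A\preceq B$ means that $B-A$ is positive semidefinite. The derivative along a vector $h$ is $\partial_h$. Logarithms without a subscript are natural.

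\section{Construction of an uncovered point}\label{sec:constr}

\subsection{A scale-invariant normalization}

We first pass to planks of equal relative width.

\begin{lemma}\label{lem:reduce}
Suppose that a convex body in $\R^d$ is covered by $k$ planks of total relative width $W$. Then some convex body of dimension at most $\min\{d,k\}$ is covered by $n$ planks of relative width $W/k$ each, where $k\le n\le2k$.
\end{lemma}

All our bounds decrease with $d$, so we may work with the new covering. From now on,
\begin{equation}\label{eq:standing}
d\le k\le n\le 2k,\qquad w=W/k,\qquad \overline W=nw\le2W .
\end{equation}
Let $a_1,\dots,a_n$ be the normals of the planks, scaled as in \eqref{eq:plank}. Consider the problem
\begin{equation}\label{eq:problem}
\min\Big\{\frac1n\sum_{i=1}^n\log\big(a_i^\top R^{-1}a_i\big)-\frac1d\log\det R\Big\}
\end{equation}
over positive definite $R$ such that $u^\top Ru\le1$ for all $u\in K-K$. Its minimizers do not depend on the lengths of the $a_i$. We will use only first-order conditions, so we do not need convexity.

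\begin{lemma}\label{lem:position}
Problem \eqref{eq:problem} has a minimizer. Choose linear coordinates in which it equals $I$. Then $|a_i|\ge1$ for all $i$. Moreover, with $b_i=a_i/|a_i|$, there are unit vectors $u_1,\dots,u_N\in K-K$, $N\le d^2$, and positive numbers $\lambda_v$ with $\sum_v\lambda_v=2$ such that
\begin{equation}\label{eq:stationary}
M:=\frac1n\sum_{i=1}^n b_ib_i^\top+\frac1d I=\sum_{v=1}^N\lambda_vu_vu_v^\top .
\end{equation}
In particular, all eigenvalues of $M$ lie in $[1/d,2]$.
\end{lemma}

\begin{example}
Suppose that $K-K$ is the unit ball of the $\ell_1$-norm. The constraint then reads $R_{vv}\le1$ for all $v$. In the original coordinates, \eqref{eq:stationary} becomes
\[
\frac1n\sum_{i=1}^n\frac{R^{-1}a_ia_i^\top R^{-1}}{a_i^\top R^{-1}a_i}+\frac1dR^{-1}=\mathrm{diag}(\lambda_1,\dots,\lambda_d).
\]
The left side is positive definite, so every constraint is active. Thus $R$ is a correlation matrix and the diagonal scale is an explicit function of $R$, just as in \cite{PCG}.
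\end{example}

We keep the coordinates of Lemma~\ref{lem:position} and set
\[
f_v(x)=\ip{M^{-1}u_v}{x},\qquad v\in[N].
\]
These linear forms decide whether a displacement stays in $K$.

\begin{lemma}\label{lem:room}
Let $\alpha_1,\dots,\alpha_N\ge0$ satisfy $\sum_v\lambda_v\alpha_v\le1/2$. Then there is a point $c$ such that $c+x\in K$ whenever $|f_v(x)|\le\alpha_v$ for all $v$.
\end{lemma}

Once the $\alpha_v$ are chosen, we translate so that $c=0$. Since $|a_i|\ge1$, the $i$th plank is contained in a set $\{x\colon|\ell_i(x)|\le w/2\}$, where $\ell_i$ is affine with gradient $b_i$. Hence the covering is contradicted by any $x$ such that
\begin{equation}\label{eq:goal}
|f_v(x)|\le\alpha_v\quad\text{for all }v\in[N],\qquad |\ell_i(x)|>w/2\quad\text{for all }i\in[n].
\end{equation}

\subsection{Moving the point, given the directions}

To each plank under consideration we attach a direction $h_i$ along which it can be escaped. The number $\ip{b_j}{h_i}^2$ measures how much a move meant for plank $i$ affects plank $j$.

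\begin{defin}
Given vectors $b_i$ and $h_i$, an index set $E$ is \emph{$\tau$-sparse} if every nonempty $J\subset E$ contains an index $j$ with
\[
\sum_{i\in J}\ip{b_j}{h_i}^2\le\tau .
\]
\end{defin}

Taking $J=\{j\}$ shows that a $\tau$-sparse set is empty if $\ip{b_j}{h_j}^2>\tau$ for all $j$. The next lemma makes the set of nearby planks sparse.

\begin{lemma}\label{lem:move}
Let $A$ be a finite set. For $i\in A$, let $\ell_i$ be an affine function with gradient $b_i$, and let $h_i\in\R^d$. Let $\Y\subset\R^d$ be a finite spanning set that contains every $b_i$, and suppose that for some $m>0$,
\begin{equation}\label{eq:rowsum}
\sum_{i\in A}\ip{y}{h_i}^2\le m\qquad\text{for all }y\in\Y .
\end{equation}
Then for all $r,\rho>0$ there is $z\in\R^d$ such that
\begin{enumerate}
\item[(i)] $|\ip{y}{z}|\le50\,r\log(3|\Y|)$ for all $y\in\Y$;
\item[(ii)] the set $\{i\in A\colon|\ell_i(z)|\le\rho\}$ is $(m\rho/r)$-sparse.
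\end{enumerate}
\end{lemma}

The point $z$ minimizes a sum of exponentials, one for each vector of $\Y$ and each sign. A set violating (ii) would give directions along which the second derivatives of this sum have a negative total.

\subsection{Updating the directions, given the point}

Sparsity concerns only the effect of the nearby planks on each other. To apply Lemma~\ref{lem:move} again with a smaller $m$, we need to control their effect on every linear form. This is possible after a change of directions.

\begin{lemma}\label{lem:directions}
Let $V\subset\R^d$ be a subspace and let $\tau,\varepsilon>0$. Let $E$ be a nonempty finite $\tau$-sparse set with $h_i\in V$ and $|h_i|^2\le\ip{b_i}{h_i}$ for $i\in E$. Then there are $h_i'\in V$, $i\in E$, such that
\[
|h_i'|^2\le\ip{b_i}{h_i'},\qquad \ip{b_i}{h_i'}\ge\ip{b_i}{h_i}-\varepsilon,\qquad
\sum_{i\in E}h_i'h_i'^\top\preceq\frac{2\tau}{\varepsilon}\,(1+\log_2|E|)\,I .
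\]
\end{lemma}

\section{Lower bounds on the total relative width}\label{sec:bounds}

\subsection{A subpolynomial loss}

We now state the main result.

\begin{thm}\label{thm:main}
Let a convex body in $\R^d$ be covered by $k$ planks of total relative width $W$, and put $L=2\log_2(4k)$. For every integer $T\ge1$,
\begin{equation}\label{eq:mainT}
W\ge\tfrac12\,(2d)^{-1/T}\,\big(800L^2T^3\big)^{-T}.
\end{equation}
Moreover,
\begin{equation}\label{eq:main}
W\ge\exp\Big(-22\sqrt{\log(2d)\,\log L}\Big).
\end{equation}
In both bounds, $d$ may be replaced by $\min\{d,k\}$.
\end{thm}

If the eigenvalues of $M$ are all of the same order, one application of Lemma~\ref{lem:move} with $h_i=b_i$ suffices and loses only a factor $O(L)$. In general, large eigenvalues force long moves, and long moves are affordable only in the corresponding eigenspaces. We therefore split the spectrum into $T$ bands and treat them from the top down. At each stage we discard the planks that later moves cannot reach, and we give new directions to the others.

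\begin{cor}\label{cor:dav}
Let $K$ be a convex body in any dimension. For any $k$ hyperplanes, $K$ contains a translate of $rK$ that meets none of them, where
\[
r=\frac1{4k}\exp\Big(-22\sqrt{\log(2k)\,\log L}\Big)=k^{-1-o(1)}.
\]
\end{cor}

The exponent $-1$ cannot be improved, as equally spaced parallel hyperplanes show.

\subsection{Any number of planks}

Theorem~\ref{thm:main} improves on \eqref{eq:BY} for large $d$ whenever $k\le\exp(d^{c})$, where $c>0$ is a small absolute constant. The next result improves on it for large $d$ and every $k$.

\begin{thm}\label{thm:dim}
If a convex body in $\R^d$ is covered by finitely many planks of total relative width $W$, then
\[
W\ge\frac1{48}\,d^{-1/3}\big(2\log(8d^2)\big)^{-1/6}.
\]
\end{thm}

Here we apply Bang's lemma from a random starting point. Its distribution is chosen so that only a small fraction of the signs change.

\begin{remark}
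The number of planks enters the proof of Theorem~\ref{thm:main} only through $\log|\Y|$ in Lemma~\ref{lem:move} and $\log_2|E|$ in Lemma~\ref{lem:directions}. We do not know whether $W\ge d^{-o(1)}$ holds with no restriction on $k$.
\end{remark}

\appendix
\section{Proofs}\label{sec:proofs}

\subsection{Proof of Lemma \ref{lem:reduce}}

Project the body orthogonally onto the span of the normals. Each plank is the preimage of a plank in this span, and the widths of the body in the normal directions do not change. The projection has dimension at most $\min\{d,k\}$.

Finitely many hyperplanes cannot cover a convex body, so $W>0$. Cover a plank of relative width $w_i$ by $\max\{1,\lceil kw_i/W\rceil\}$ parallel planks of relative width $W/k$. The total number is at least $k$ and at most $\sum_i(kw_i/W+1)=2k$. \qed

\subsection{Proof of Lemma \ref{lem:position}}

Let $F$ be the objective in \eqref{eq:problem}. The feasible set is nonempty, and it is bounded because $K-K$ contains a neighbourhood of $0$. For each $i$, choose $u\in K-K$ with $\ip{a_i}{u}=1$. For feasible $R$, the Cauchy--Schwarz inequality gives
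\[
1\le (a_i^\top R^{-1}a_i)(u^\top Ru)\le a_i^\top R^{-1}a_i .
\]
Hence $F(R)\ge-\frac1d\log\det R$, which tends to infinity as $R$ approaches a singular matrix. So a minimizer $R$ exists.

The substitution $x\mapsto R^{1/2}x$, $a_i\mapsto R^{-1/2}a_i$ changes $F$ by a constant and sends the minimizer to $I$. In the new coordinates, $K-K$ lies in the unit ball and $|a_i|\ge1$. For symmetric $H$,
\begin{equation}\label{eq:firstorder}
F(I+sH)=F(I)-s\,\tr(MH)+o(s),
\end{equation}
where $M$ is given by the first expression in \eqref{eq:stationary}.

Let $U=\{u\in K-K\colon|u|=1\}$. The matrices $uu^\top$, $u\in U$, form a compact set and have trace $1$, so the convex cone they generate is closed. Suppose that $M$ is not in this cone. By separation, there is a symmetric $H$ with $\tr(MH)>0$ and $u^\top Hu\le0$ on $U$. After subtracting a small multiple of $I$ from $H$, we may assume that both inequalities are strict. Then $u^\top Hu<0$ on a neighbourhood of $U$, and on the rest of $K-K$ the norm $|u|$ is bounded away from $1$. Therefore $I+sH$ is feasible for small $s>0$, and \eqref{eq:firstorder} contradicts minimality.

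Thus $M$ lies in the cone. Carath\'eodory's theorem gives \eqref{eq:stationary} with $N\le d(d+1)/2\le d^2$. Taking traces yields $\sum_v\lambda_v=\tr M=2$. Finally, $I/d\preceq M\preceq(\tr M)I$. \qed

\subsection{Proof of Lemma \ref{lem:room}}

By increasing the $\alpha_v$, we may assume that $\sum_v\lambda_v\alpha_v=1/2$. Write $u_v=p_v-q_v$ with $p_v,q_v\in K$, and put $c=\sum_v\lambda_v\alpha_v(p_v+q_v)$. By \eqref{eq:stationary}, $x=MM^{-1}x=\sum_v\lambda_vf_v(x)u_v$. Hence
\[
c+x=\sum_v\lambda_v\big[(\alpha_v+f_v(x))\,p_v+(\alpha_v-f_v(x))\,q_v\big].
\]
If $|f_v(x)|\le\alpha_v$ for all $v$, this is a convex combination of points of $K$. \qed

\subsection{Proof of Lemma \ref{lem:move}}

Write $G_{ji}=\ip{b_j}{h_i}$. Since $b_j\in\Y$, we have $\sum_{i\in A}G_{ji}^2\le m$ for every $j\in A$. If $\rho\ge r$, every subset of $A$ is therefore $(m\rho/r)$-sparse, and $z=0$ works. So assume $\rho<r$.

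\textbf{Weights.} Fix $y\in\Y$. The linear map $\omega\mapsto\big(\frac1{2m}\sum_j\omega_jG_{ji}^2\big)_{i\in A}$ preserves nonnegative vectors and has norm at most $1/2$ on $\ell_1$. By the Neumann series, there is a nonnegative solution $\omega=\omega^y$ of
\[
\omega_i=\ip{y}{h_i}^2+\frac1{2m}\sum_{j\in A}\omega_jG_{ji}^2,\qquad i\in A .
\]
This equation and \eqref{eq:rowsum} give
\begin{equation}\label{eq:omega}
\sum_{i\in A}\omega_i\le2m,\qquad \ip{y}{h_i}^2\le\omega_i,\qquad \sum_{j\in A}\omega_jG_{ji}^2\le2m\,\omega_i .
\end{equation}

\textbf{The function to be minimized.} Let
\[
\varphi(s)=\sqrt{s^2+(12r)^2}-\sqrt{s^2+\rho^2}.
\]
Then $0\le\varphi\le12r$. The derivatives of the two square roots have the same sign and absolute value at most $1$, so $|\varphi'|\le1$. The second derivative of $\sqrt{s^2+a^2}$ is $a^2(s^2+a^2)^{-3/2}$, and $2^{3/2}<3$. Hence
\begin{equation}\label{eq:phi}
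\varphi''(s)\le\frac1{12r}-\frac1{3\rho}\,\mathbf 1_{\{|s|\le\rho\}} .
\end{equation}
Put $\gamma=1/(50r)$ and $\kappa=1/(96mr)$, and define
\[
\Psi_y(z)=\sum_{j\in A}\omega^y_j\,\varphi(\ell_j(z)),\qquad
\Xi(z)=\sum_{y\in\Y}\ \sum_{\sigma=\pm1}\exp\big(\sigma\gamma\ip{y}{z}+\kappa\Psi_y(z)\big).
\]
By \eqref{eq:omega}, $0\le\kappa\Psi_y\le\kappa\cdot2m\cdot12r=1/4$. Since $\Y$ spans $\R^d$, the smooth function $\Xi$ tends to infinity with $|z|$. Let $z$ be a global minimizer. For every $y\in\Y$,
\[
\exp(\gamma|\ip{y}{z}|)\le\Xi(z)\le\Xi(0)\le2e^{1/4}|\Y|\le3|\Y| .
\]
This proves (i).

\textbf{Sparsity.} Suppose that (ii) fails. Then there is a nonempty $J\subset A$ such that
\begin{equation}\label{eq:core}
|\ell_j(z)|\le\rho\quad\text{and}\quad\sum_{i\in J}G_{ji}^2>\frac{m\rho}{r}\qquad\text{for all }j\in J .
\end{equation}
Fix $y\in\Y$, and write $\omega=\omega^y$ and $\omega(J)=\sum_{i\in J}\omega_i$. By \eqref{eq:phi}, \eqref{eq:omega} and \eqref{eq:core},
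\begin{align*}
\sum_{i\in J}\partial_{h_i}^2\Psi_y(z)
&=\sum_{j\in A}\omega_j\,\varphi''(\ell_j(z))\sum_{i\in J}G_{ji}^2\\
&\le\frac1{12r}\sum_{i\in J}\sum_{j\in A}\omega_jG_{ji}^2-\frac1{3\rho}\sum_{j\in J}\omega_j\sum_{i\in J}G_{ji}^2\\
&\le\Big(\frac{m}{6r}-\frac{m}{3r}\Big)\omega(J)=-\frac m{6r}\,\omega(J).
\end{align*}
By the Cauchy--Schwarz inequality and \eqref{eq:omega},
\[
\big(\partial_{h_i}\Psi_y(z)\big)^2\le\Big(\sum_{j\in A}\omega_j\Big)\Big(\sum_{j\in A}\omega_jG_{ji}^2\Big)\le4m^2\omega_i .
\]
Let $\mathcal E=\exp(\sigma\gamma\ip{y}{\cdot}+\kappa\Psi_y)$ be one of the terms of $\Xi$. At the point $z$,
\begin{align*}
\frac1{\mathcal E}\sum_{i\in J}\partial_{h_i}^2\mathcal E
&=\kappa\sum_{i\in J}\partial_{h_i}^2\Psi_y+\sum_{i\in J}\big(\sigma\gamma\ip{y}{h_i}+\kappa\,\partial_{h_i}\Psi_y\big)^2\\
&\le\Big(-\frac{\kappa m}{6r}+2\gamma^2+8\kappa^2m^2\Big)\omega(J)\\
&=\Big(-\frac1{576}+\frac1{1250}+\frac1{1152}\Big)\frac{\omega(J)}{r^2}.
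\end{align*}
The constant in parentheses is negative, so every term of $\Xi$ contributes a nonpositive amount. For $y=b_j$ with $j\in J$, we have $\omega(J)\ge\sum_{i\in J}G_{ji}^2>0$, and the contribution is negative. Hence $\sum_{i\in J}\partial_{h_i}^2\Xi(z)<0$, which is impossible at a minimizer. \qed

\subsection{Proof of Lemma \ref{lem:directions}}

\textbf{Layers.} Repeatedly remove from $E$ an index provided by the definition of sparsity, and order $E$ by the time of removal. Then
\[
\sum_{i\in E,\ i\ge j}\ip{b_j}{h_i}^2\le\tau\qquad\text{for all }j\in E .
\]
For a nonempty $Z\subset E$, exchanging the order of summation gives
\[
\sum_{i\in Z}\ \sum_{j\in Z,\ j\le i}\ip{b_j}{h_i}^2\le\tau|Z| .
\]
So the inner sum is at most $2\tau$ for at least half of the $i\in Z$. Start with $Z=E$, let these indices form a layer, and repeat with the remaining ones. This splits $E$ into at most $1+\log_2|E|$ layers, and each layer $Y$ satisfies
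\begin{equation}\label{eq:layer}
\sum_{j\in Y,\ j\le i}\ip{b_j}{h_i}^2\le2\tau\qquad\text{for all }i\in Y .
\end{equation}

\textbf{New directions.} Let $p_j$ be the orthogonal projection of $b_j$ onto $V$, and put $\beta=\varepsilon/(2\tau)$. For $i$ in a layer $Y$, define
\[
S_i=I+\beta\sum_{j\in Y,\ j\le i}p_jp_j^\top,\qquad h_i'=S_i^{-1}p_i .
\]
The matrix $S_i$ maps $V$ onto itself, so $h_i'\in V$. Since $S_i\succeq I$,
\[
|h_i'|^2=p_i^\top S_i^{-2}p_i\le p_i^\top S_i^{-1}p_i=\ip{b_i}{h_i'} .
\]
Put $g=\ip{b_i}{h_i}=\ip{p_i}{h_i}\ge0$. By \eqref{eq:layer}, $h_i^\top S_ih_i\le|h_i|^2+\varepsilon\le g+\varepsilon$. The Cauchy--Schwarz inequality gives $g^2\le(p_i^\top S_i^{-1}p_i)(h_i^\top S_ih_i)$, and so
\[
\ip{b_i}{h_i'}\ge\frac{g^2}{g+\varepsilon}\ge g-\varepsilon .
\]
Finally, let $S_i^-=S_i-\beta p_ip_i^\top$. This is the matrix of the preceding index of $Y$, or $I$ if $i$ is the first one. It is positive definite, so $0<1-\beta p_i^\top S_i^{-1}p_i\le1$. By the Sherman--Morrison formula,
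\[
(S_i^-)^{-1}-S_i^{-1}=\frac{\beta\,h_i'h_i'^\top}{1-\beta p_i^\top S_i^{-1}p_i}\succeq\beta\,h_i'h_i'^\top .
\]
The left side telescopes over $Y$, which gives $\beta\sum_{i\in Y}h_i'h_i'^\top\preceq I$. Summing over the layers completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:main}}

By Lemma~\ref{lem:reduce}, we may assume \eqref{eq:standing}. This also justifies replacing $d$ by $\min\{d,k\}$. Put
\[
\Gamma=(2d)^{1/T},\qquad B=800L^2T^3,
\]
and suppose that $\Gamma B^T\,\overline W\le1$. We will construct a point satisfying \eqref{eq:goal} with $\alpha_v=1/4$ for all $v$. This choice is allowed in Lemma~\ref{lem:room}, because $\sum_v\lambda_v=2$. The contradiction shows that $2W\ge\overline W>\Gamma^{-1}B^{-T}$, which proves \eqref{eq:mainT}.

\textbf{Bands.} Let $\eta_t=2\Gamma^{-t}$, so that $\eta_0=2$ and $\eta_T=1/d$. Split an orthonormal eigenbasis of $M$ into $T$ groups, possibly empty, so that the eigenvalues in group $t$ lie in $[\eta_t,\eta_{t-1}]$. Let $\Pi_t$ be the orthogonal projection onto the span of group $t$, and let $V_t$ be the range of $\Pi_1+\dots+\Pi_t$.

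Since $|b_i|=1$, we can partition $[n]$ into sets $I_1,\dots,I_T$ such that $|\Pi_tb_i|^2\ge1/T$ for $i\in I_t$. By \eqref{eq:stationary},
\begin{equation}\label{eq:band}
\sum_{i\in I_t}(\Pi_tb_i)(\Pi_tb_i)^\top\preceq n\,\Pi_tM\Pi_t\preceq n\eta_{t-1}I .
\end{equation}

\textbf{Parameters.} For $1\le t\le T$, set
\[
m_t=2n\eta_{t-1},\qquad r_t=8T^2\,\overline WB^{T-t}\eta_{t-1},\qquad \delta_t=50Lr_t .
\]
Set also
\[
\rho_t=\overline WB^{T-t}\eta_t/L\quad\text{for }t<T,\qquad \rho_T=w/2 .
\]
For $t<s\le T$ we have $\eta_{s-1}\le\eta_t$ and $B^{T-s}\le B^{T-t}/B$. We also have $\eta_t\ge1/d\ge1/n$ and $B\ge L$. Therefore
\begin{equation}\label{eq:scales}
\delta_s\le\frac{400L^2T^2}{B}\,\rho_t=\frac{\rho_t}{2T},\qquad \rho_t\ge\frac{\overline W}n=w\qquad(t<s\le T).
\end{equation}

\textbf{The invariant.} At the start of stage $t$ we have a point $x_{t-1}$, a set $A_t\subset I_1\cup\dots\cup I_t$, and vectors $h_i\in V_t$, $i\in A_t$, such that
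\begin{equation}\label{eq:inv}
|h_i|^2\le\ip{b_i}{h_i},\qquad \ip{b_i}{h_i}\ge\frac1T-\frac{t-1}{2T^2},\qquad \sum_{i\in A_t}h_ih_i^\top\preceq m_tI .
\end{equation}
For $t=1$, take $x_0=0$, $A_1=I_1$ and $h_i=\Pi_1b_i$. Then \eqref{eq:inv} follows from the choice of $I_1$ and from \eqref{eq:band}.

\textbf{Moving the point.} At stage $t$, let
\[
\Y_t=\{b_i\colon i\in[n]\}\cup\{\eta_tM^{-1}u_v\colon v\in[N]\}.
\]
This set spans $\R^d$ by \eqref{eq:stationary}. It has at most $2k+k^2\le3k^2$ elements, so $\log(3|\Y_t|)\le L$. The subspace $V_t$ is invariant under $M$, and the eigenvalues of $M$ on it are at least $\eta_t$. Hence the projection of each $y\in\Y_t$ onto $V_t$ has norm at most $1$. As the $h_i$ lie in $V_t$, the last part of \eqref{eq:inv} gives \eqref{eq:rowsum} with $m=m_t$.

Apply Lemma~\ref{lem:move} to the functions $\ell_i(x_{t-1}+\cdot)$, $i\in A_t$, with parameters $m_t,r_t,\rho_t$. Call the resulting vector $z_t$, and put $x_t=x_{t-1}+z_t$. Then
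\begin{equation}\label{eq:step}
|\ip{b_i}{z_t}|\le\delta_t\quad\text{for all }i\in[n],\qquad |f_v(z_t)|\le\delta_t/\eta_t\quad\text{for all }v\in[N].
\end{equation}
Moreover, the set $E_t=\{i\in A_t\colon|\ell_i(x_t)|\le\rho_t\}$ is $\tau_t$-sparse, where
\[
\tau_t=\frac{m_t\rho_t}{r_t}=\frac{n\rho_t}{4T^2\,\overline WB^{T-t}} .
\]

\textbf{Updating the directions.} Let $t<T$, so that $\tau_t=n\eta_t/(4T^2L)$. If $E_t$ is nonempty, apply Lemma~\ref{lem:directions} to it with $V=V_t$ and $\varepsilon=1/(2T^2)$. Since $1+\log_2n\le L$, the new directions satisfy
\[
\sum_{i\in E_t}h_i'h_i'^\top\preceq4T^2L\,\tau_tI=n\eta_tI .
\]
Put $A_{t+1}=E_t\cup I_{t+1}$. Use the directions $h_i'$ on $E_t$ and $\Pi_{t+1}b_i$ on $I_{t+1}$. By Lemma~\ref{lem:directions} and \eqref{eq:band}, the invariant \eqref{eq:inv} holds at stage $t+1$.

\textbf{The point $x_T$ avoids all planks.} At the last stage, $\tau_T=1/(8T^2)$ because $\overline W=nw$. On the other hand, \eqref{eq:inv} gives $\ip{b_j}{h_j}^2\ge1/(4T^2)$ for all $j\in A_T$. So $E_T$ is empty, that is, $|\ell_j(x_T)|>w/2$ for all $j\in A_T$.

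Every index $i\notin A_T$ belongs to $A_t\setminus E_t$ for some $t<T$. By \eqref{eq:step} and \eqref{eq:scales},
\[
|\ell_i(x_T)|\ge|\ell_i(x_t)|-\sum_{s>t}\delta_s>\rho_t-\frac{\rho_t}2\ge\frac w2 .
\]

\textbf{The point $x_T$ lies in $K$.} By \eqref{eq:step} and $\eta_{t-1}/\eta_t=\Gamma$,
\[
|f_v(x_T)|\le\sum_{t=1}^T400LT^2\,\overline WB^{T-t}\,\Gamma\le400LT^3\,\Gamma B^{T-1}\,\overline W=\frac{\Gamma B^T\,\overline W}{2L}\le\frac14 .
\]
Thus $x_T$ satisfies \eqref{eq:goal}, and \eqref{eq:mainT} is proved.

\textbf{Choice of $T$.} Put $\Lambda=\sqrt{\log(2d)\log L}$, and note that $L\ge4$ and $\Lambda\ge\log2$.

Suppose first that $L\le2d$, and take $T=\lceil\Lambda/\log L\rceil$. Then $T\le2\Lambda/\log L\le2\sqrt{\log(2k)}\le L$. It follows that $800L^2T^3\le L^{10}$. Also $(2d)^{1/T}\le e^{\Lambda}$. So \eqref{eq:mainT} gives $W\ge\frac12e^{-\Lambda}e^{-20\Lambda}\ge e^{-22\Lambda}$.

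If $L>2d$, then $e^{-22\Lambda}\le(2d)^{-22}$. This is smaller than the bound of Theorem~\ref{thm:dim}, whose proof below does not use the present theorem. This proves \eqref{eq:main}. \qed

\subsection{Proof of Corollary \ref{cor:dav}}

By convexity, $z+rK\subset K$ for every $z\in(1-r)K$. The set of $z$ for which $z+rK$ meets a given hyperplane is a plank. Its width relative to $(1-r)K$ is $r/(1-r)\le2r$. The $k$ planks obtained in this way have total relative width at most $2kr$. This is less than the bound \eqref{eq:main} with $d$ replaced by $k$, so they do not cover $(1-r)K$. \qed

\subsection{Proof of Theorem \ref{thm:dim}}

Assume \eqref{eq:standing} and put $\zeta=\sqrt{2\log(8d^2)}$. Suppose that
\begin{equation}\label{eq:small}
\overline W^3\le\frac1{24^3\,\zeta d}.
\end{equation}
We will construct a point satisfying \eqref{eq:goal}. Since $\overline W\le2W$, this proves the theorem. Write $\|x\|_M^2=x^\top M^{-1}x$. By \eqref{eq:stationary}, $\|x\|_M^2=\sum_v\lambda_vf_v(x)^2$.

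\textbf{A covariance matrix.} Let $S$ maximize $\prod_ib_i^\top Sb_i$ over positive semidefinite matrices with $\tr(M^{-1}S)=1$. This set is compact and contains $M/d$, so the maximum exists and is positive. Put $\sigma_i=(b_i^\top Sb_i)^{1/2}>0$. For $x\ne0$, the derivative of the logarithm of the product along the segment from $S$ to $xx^\top/\|x\|_M^2$ is nonpositive at $S$. This means that
\begin{equation}\label{eq:sigma}
\frac1n\sum_{i=1}^n\frac{\ip{b_i}{x}^2}{\sigma_i^2}\le\|x\|_M^2\qquad\text{for all }x\in\R^d .
\end{equation}

\textbf{A random starting point.} Let $\xi\sim\mathcal N(0,S)$, and let $s_v$ be the standard deviation of $f_v(\xi)$. Then $\sum_v\lambda_vs_v^2=\tr(M^{-1}S)=1$, and so $\sum_v\lambda_vs_v\le\sqrt2$. Since $\sqrt2/6+1/4<1/2$, we may apply Lemma~\ref{lem:room} with
\[
\alpha_v=\frac{s_v}6+\frac18 .
\]
This fixes the origin and the functions $\ell_i$. Put $y=\xi/(6\zeta)$.

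With probability at least $1-2Ne^{-\zeta^2/2}\ge3/4$, we have $|f_v(y)|\le s_v/6$ for all $v$. The variable $\ell_i(y)$ is Gaussian with standard deviation $\sigma_i/(6\zeta)$, so
\[
\mathbb P\big(|\ell_i(y)|\le3\overline W\sigma_i\big)\le\frac{36\,\zeta\overline W}{\sqrt{2\pi}}\le15\,\zeta\overline W .
\]
By Markov's inequality, with probability at least $1/2$,
\begin{equation}\label{eq:near}
\frac1n\big|\{i\colon|\ell_i(y)|\le3\overline W\sigma_i\}\big|\le30\,\zeta\overline W .
\end{equation}
Fix $y$ for which both events hold.

\textbf{Bang's lemma.} Choose signs $\epsilon^0_i$ with $\epsilon_i^0\ell_i(y)\ge0$. For $\epsilon\in\{-1,1\}^n$, let
\[
z(\epsilon)=w\sum_{i=1}^n(\epsilon_i-\epsilon_i^0)\,b_i,\qquad \Phi(\epsilon)=\frac12|z(\epsilon)|^2+w\sum_{i=1}^n\epsilon_i\ell_i(y).
\]
Let $\epsilon$ maximize $\Phi$, and write $z=z(\epsilon)$. Flipping $\epsilon_i$ changes $\Phi$ by $2w^2-2w\,\epsilon_i\ell_i(y+z)$. Therefore
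\begin{equation}\label{eq:bang}
\epsilon_i\,\ell_i(y+z)\ge w\qquad\text{for all }i\in[n].
\end{equation}

\textbf{Few signs change.} Let $J=\{i\colon\epsilon_i\ne\epsilon_i^0\}$ and $\nu=|J|/n$. For any $x$, the Cauchy--Schwarz inequality and \eqref{eq:stationary} give
\[
\ip{x}{z}^2\le4w^2|J|\sum_{i=1}^n\ip{b_i}{x}^2\le4\overline W^2\nu\;x^\top Mx .
\]
Taking $x=M^{-1}z$ yields $\|z\|_M^2\le4\overline W^2\nu$.

For $i\in J$, we have $\epsilon_i\ell_i(y)\le0$, so \eqref{eq:bang} implies $|\ell_i(y)|\le|\ip{b_i}{z}|$. Each such $i$ is thus either counted in \eqref{eq:near} or satisfies $|\ip{b_i}{z}|>3\overline W\sigma_i$. By \eqref{eq:sigma},
\[
\nu\le30\,\zeta\overline W+\frac{\|z\|_M^2}{9\overline W^2}\le30\,\zeta\overline W+\frac49\,\nu .
\]
Hence $\nu\le54\,\zeta\overline W$ and $\|z\|_M^2\le216\,\zeta\overline W^3$. Since $|u_v|=1$ and $M\succeq I/d$, assumption \eqref{eq:small} gives
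\[
f_v(z)^2\le\|u_v\|_M^2\,\|z\|_M^2\le216\,d\,\zeta\overline W^3\le\frac1{64}.
\]
So $|f_v(y+z)|\le\alpha_v$ for all $v$. Together with \eqref{eq:bang}, this shows that $y+z$ satisfies \eqref{eq:goal}. \qed

\end{document}
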